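\documentclass[10pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rek}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\B}{\mathbf{B}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\floor}[1]{\left\lfloor#1\right\rfloor}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\re}{Re}

\title{The maximal length of an integral factorial ratio}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the largest number of factorials in an integral factorial ratio of height $D$ is asymptotic to $(18e^{2\gamma}/\pi^2)D^2(\log\log D)^2$. We also find the corresponding asymptotic formula for bounded step functions. This gives the optimal form of two theorems of Bell and Bober, and shows that an upper bound of Soundararajan is sharp, including its constant. As a consequence, there are irreducible integral factorial ratios of arbitrarily large height.
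\end{abstract}

\maketitle

\section{Introduction}

Given positive integers $a_1,\dots,a_K,b_1,\dots,b_L$ with
\begin{equation}\label{admissible}
\sum_{k=1}^K a_k=\sum_{l=1}^L b_l\qquad\text{and}\qquad a_k\ne b_l\ \text{ for all }k,l,
\end{equation}
consider the factorial ratio
\[
u_n=\frac{(a_1n)!\cdots(a_Kn)!}{(b_1n)!\cdots(b_Ln)!}.
\]
It is called \emph{integral} if every $u_n$ is an integer. By a criterion of Landau, this happens exactly when the periodic step function
\begin{equation}\label{f-def}
f(x)=\sum_{k=1}^K\floor{a_kx}-\sum_{l=1}^L\floor{b_lx}
\end{equation}
takes no negative value. We call a function \eqref{f-def} that satisfies \eqref{admissible} \emph{admissible}. Its \emph{height} is $L-K$ and its \emph{length} is $L+K$. Write $\B(D)$ for the greatest length of a nonnegative admissible function of height $D$, and $\B^*(A)$ for the greatest length of an admissible function with $|f|\le A$.

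The integral ratios of height $1$ were classified by Bober \cite{Bober}, and his list shows that $\B(1)=9$. Borisov \cite{Borisov} was led by the study of cyclic quotient singularities to conjecture that $\B^*(A)$ is always finite. Bell and Bober \cite{BB} proved this, with the bounds
\[
\B(D)\ll D^2(\log D)^2,\qquad \B^*(A)\ll A^2(\log A)^2;
\]
the second was also found by Bombieri and Bourgain \cite{BoBo}. Schmerling \cite{Sch} obtained $\B(D)\ll D^2(\log\log D)^2$, and Soundararajan \cite{Sound} proved that
\begin{equation}\label{sound}
\B(D)\le(1+o(1))\frac{18e^{2\gamma}}{\pi^2}D^2(\log\log D)^2.
\end{equation}
Much less was known in the other direction. The inequality $\B(D)\ge9D$ is noted in \cite{BB}, along with computations suggesting that it may be an equality for $D=2$ and $3$, and we know of no earlier superlinear lower bound.

We show that \eqref{sound} is in fact an asymptotic equality. Throughout, put
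\[
\eps(x)=\frac{\log\log\log x}{\sqrt{\log\log x}}.
\]

\begin{thm}\label{thm-height}
As $D\to\infty$ through the integers,
\[
\B(D)=\bigl(1+O(\eps(D))\bigr)\frac{18e^{2\gamma}}{\pi^2}D^2(\log\log D)^2.
\]
\end{thm}

The same construction settles the quantitative form of Borisov's problem.

\begin{thm}\label{thm-bounded}
As $A\to\infty$,
\[
\B^*(A)=\bigl(1+O(\eps(A))\bigr)\frac{72e^{2\gamma}}{\pi^2}A^2(\log\log A)^2.
\]
\end{thm}

\begin{rek}
In both theorems the upper bound follows from Soundararajan's mean square estimate, which we quote as Proposition \ref{mean-square}. Our contribution is the lower bound. It comes from Theorem \ref{construction}, proved in Section \ref{main-section}.
\end{rek}

Following \cite{Sound2}, where many examples of height $2$ are given, call an integral factorial ratio \emph{irreducible} if it is not a product of two integral ratios of smaller height. The rapid growth of $\B(D)$ forces such ratios to exist at every scale.

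\begin{cor}\label{irreducible}
Fix $\theta<1$. For every sufficiently large integer $D$ there is an irreducible integral factorial ratio whose height lies in $(\theta D,D]$.
\end{cor}

To describe the method, let $f$ have length $N$ and height $D$, and put $P(x)=\sum\sin(2\pi a_kx)-\sum\sin(2\pi b_lx)$. Away from the jumps,
\[
f(x)-\frac D2=\frac1\pi\sum_{k\ge1}\frac{P(kx)}k.
\]
We arrange two things at once. The first is that $P(px)$ is uniformly close to $-P(x)$ for almost all primes $p$ up to nearly $\log N$, so that the series gains a factor of order $\log\log N$. The second is that $\max|P|$ is asymptotic to its least possible value $\sqrt{N/2}$. Our building blocks have coefficients given by a square wave evaluated along a quadratic phase. The phase is chosen so that the Gauss sum attached to the $a$th harmonic carries the Liouville sign $\lambda(a)$. When dilates of a block are superposed with Liouville signs, the harmonics reassemble into a square wave in the variable $x$. A Rokhlin tower for the maps $x\mapsto px$ keeps these square waves on disjoint sets.

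Several ingredients are borrowed. Liouville signs on smooth numbers are what make the mean square small in \cite{Sound}. Quadratic phases followed by a random correction produce Kahane's ultraflat polynomials \cite{Kahane,BoBo2}. The plan of composing a nearly $\pm1$-valued function with quadratic phases, and then rounding, is that of the recent OpenAI construction of real Littlewood polynomials with asymptotically minimal maximum \cite{OpenAI}. There the harmonics are kept apart by a hypergraph packing, whereas here they are made to recombine. Our tower is a quantitative relative of those in \cite{OW}, built with random priorities as in \cite{LS}, and we measure random sums by the interpolation norm of \cite{MS}. We prove what we need of all these.

\subsection{Notation}
We write $\{x\}=x-\floor x$, $\psi(x)=\frac12-\{x\}$ and $e(x)=e^{2\pi ix}$. The distance from $x$ to the nearest integer is $\|x\|$, and $\gamma$ is Euler's constant. The letter $p$ denotes a prime and $v_p$ the $p$-adic valuation. Liouville's function $\lambda$ is extended multiplicatively to the positive rationals. The usual norms of a vector $v$ are $|v|_1$, $|v|_2$ and $|v|_\infty$. Implied constants are absolute unless a subscript says otherwise. The integer $N$ is always sufficiently large, and
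\[
\ell=\log\log N.
\]

\section{From bounded step functions to factorial ratios}

We begin with the two results that we quote.

\begin{prop}[Landau \cite{Landau}]
The ratio $u_n$ is an integer for every $n\ge1$ if and only if the function \eqref{f-def} is nonnegative on $\R$.
\end{prop}

An admissible function of height $D$ satisfies $f(x)+f(-x)=D$ outside a discrete set. So if it is nonnegative, then $|f-D/2|\le D/2$.

\begin{prop}[Soundararajan {\cite[Proposition 3.4]{Sound}}]\label{mean-square}
Let $f$ be admissible, of height $D$ and length $n$, where $2^m\le n<2^{m+1}$. With $p_j$ the $j$th prime,
\[
\int_0^1\Bigl(f(x)-\frac D2\Bigr)^2\ud x\ge\frac n{12}\prod_{j=1}^m\frac{p_j-1}{p_j+1}.
\]
\end{prop}

By Mertens' theorem, the right side is
\begin{equation}\label{mean-square-size}
\Bigl(1+O\Bigl(\frac{\log\log\log n}{\log\log n}\Bigr)\Bigr)\frac{\pi^2}{72e^{2\gamma}}\frac n{(\log\log n)^2}.
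\end{equation}

The next lemma makes a bounded step function nonnegative. In terms of factorial ratios, it multiplies by a random multinomial coefficient.

\begin{lem}\label{lift}
Let $f_0$ be admissible, of length $n$ and height $D_0\ge0$, with all parameters at most $N^3$. Let $D$ be an integer such that $D-D_0\ge N^{1/3}$ and
\[
\max|f_0|\le\Bigl(\frac12-\frac1\ell\Bigr)(D-D_0).
\]
Then $\B(D)\ge n-D-2$.
\end{lem}

\begin{proof}
Put $R=\lceil\ell^2\rceil!$, so that $R\le N$, and let $\mathcal M=\{x:\|Rx\|\ge N^{-3}\}$. If $x\in\mathcal M$ and $1\le k\le\ell^2$, then $\|kx\|\ge N^{-4}$, and so $|\sum_{b\le N^5}e(kbx)|\le N^4$. By the Erd\H os--Tur\'an inequality, the mean of $\{bx\}$ over $1\le b\le N^5$ is therefore $\frac12+O(\ell^{-2})$.

Let $m=D-D_0+1$. Choose $b'_1,\dots,b'_m$ independently and uniformly from $\{1,\dots,N^5\}$, and put $\sigma(x)=\sum_j\{b'_jx\}$. By Hoeffding's inequality, at a given $x\in\mathcal M$ the bound
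\begin{equation}\label{sigma}
\sigma(x)\ge\Bigl(\frac12-\frac1\ell\Bigr)m
\end{equation}
fails with probability at most $\exp(-m/\ell^2)$. The function $\sigma$ is right continuous, and it increases between consecutive fractions of denominator at most $N^5$. Hence \eqref{sigma} holds on all of $\mathcal M$ once it holds at those fractions that lie in $\mathcal M$ and at the left endpoints of the components of $\mathcal M$. Modulo $1$ there are $O(N^{10})$ such points, so some choice of the $b'_j$ works.

Now let
\[
f(x)=f_0(Rx)+\floor{(b'_1+\dots+b'_m)x}-\sum_{j=1}^m\floor{b'_jx}=f_0(Rx)+\floor{\sigma(x)}.
\]
On $\mathcal M$ we have $f\ge0$ by \eqref{sigma}, since $\max|f_0|$ is an integer. Off $\mathcal M$ the value of $f_0(Rx)$ is $0$ or $D_0$, so again $f\ge0$. After common terms are cancelled, $f$ is admissible, of height $D$ and length at least $n-(m+1)$.
\end{proof}

\section{Proof of the main theorem}\label{main-section}

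We shall construct step functions whose maximum is asymptotically as small as Proposition \ref{mean-square} permits.

\begin{thm}\label{construction}
For every large $N$ there is an admissible function $f$, with all parameters at most $N^3$, of length $(1+O(1/\ell))N$ and height $O(\sqrt N\ell^{-3})$, such that
\[
\max|f|\le\bigl(1+O(\eps(N))\bigr)\frac{\pi}{6\sqrt2\,e^\gamma}\frac{\sqrt N}{\log\log N}.
\]
\end{thm}

We first deduce the results of the introduction from it.

\begin{proof}[Proof of Theorems \ref{thm-height} and \ref{thm-bounded}]
The mean of an admissible function is half its height. So the integral in Proposition \ref{mean-square} is at most $A^2$ when $|f|\le A$, and it is at most $D^2/4$ when $f\ge0$. Both upper bounds now follow from \eqref{mean-square-size}.

For the lower bounds, apply Theorem \ref{construction} with
\[
N=\floor{(1-C\eps(A))\frac{72e^{2\gamma}}{\pi^2}A^2(\log\log A)^2},
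\]
so that $\ell=\log\log A+O(1)$. If the constant $C$ is large enough, the resulting function $f_0$ has $\max|f_0|\le(1-\eps(A))A$. This proves Theorem \ref{thm-bounded}. For Theorem \ref{thm-height} take $A=D/2$, and replace $f_0$ by $-f_0$ if its height is negative. Its height is $O(D\ell^{-2})$, so Lemma \ref{lift} applies and gives $\B(D)\ge(1+O(1/\ell))N$.
\end{proof}

\subsection{Parameters}
For the rest of this section write $\eps=\eps(N)=\ell^{-1/2}\log\ell$, and set
\[
y=\ell^{-23}\log N,\qquad z=\tfrac1{20}\log N,\qquad Z=\lceil\ell^8\log N\rceil,\qquad R=\lceil\ell^{22}\rceil.
\]
Fix a prime $q\in[\ell^{13},2\ell^{13}]$. Let $\mathcal P$ be the set of primes $p\le y$ other than $q$. Let $\Gamma$ be the multiplicative group generated by $\mathcal P$, and $\Gamma^+$ the set of integers in $\Gamma$. Mertens' estimates give
\begin{equation}\label{mertens}
\sum_{k\in\Gamma^+}\frac1k\ll\ell,\qquad\sum_{k\in\Gamma^+}\frac{\log k}k\ll\ell^2,\qquad
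\Pi:=\sum_{k\in\Gamma^+}\frac{\lambda(k)}k=(1+O(\eps))\frac{\pi^2}{6e^\gamma\ell}.
\end{equation}
Put
\[
\Delta=\prod_{p\in\mathcal P}p^{2R},\quad T=q\Delta^2,\quad Y=T^{10},\quad X=q\floor{\frac{2N}{qY}},\quad H=\frac{\sqrt{XY}}2.
\]
Since $\log\Delta\asymp(\log N)/\ell$, we have $Y=N^{o(1)}$, while $\Delta$ exceeds any fixed power of $Z$. Also $N-qY\le XY/2\le N$ and $H\le\sqrt{N/2}$.

Let $M$ be the product, over the odd primes $p\le z$ other than $q$, of the largest power of $p$ not exceeding $Z$. Then $M\le Z^{\pi(z)}=N^{1/20+o(1)}$. The letters $a,a'$ will always denote \emph{odd} integers in $[1,Z]$, and we write
\[
a^*=a/(a,M).
\]
Thus $a^*$ is the part of $a$ composed of $q$ and of primes exceeding $z$. In particular $(a^*,\Delta)=1$, and $a\mid M$ whenever $a\in\Gamma$.

The letter $c$ will denote an integer with $0\le c<Y/2$. It indexes the disjoint sets
\[
I_c=\{x\in\R:c<Y\|x\|<c+1\}.
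\]
Call $c$ \emph{generic} if $\|mc/Y\|>T^{-5}$ for all $1\le m\le T^3$. Each $m$ excludes at most $2T^5+m$ values of $c$, so at most $3Y/T^2$ values are not generic.

Our trigonometric sums will be concentrated on the following sets. For $d\in\Gamma^+$ with $d\le y\Delta$, let $E_{c,a}(d)$ be the set of real $x$ such that
\begin{equation}\label{E-def}
\|qdx\pm qac/Y\|\le qa/Y
\end{equation}
for some choice of sign. Let $E_{c,a}$ be the union of these sets over all such $d$.

\begin{lem}\label{generic}
Let $c$ be generic and let $x\in\R$.
\begin{enumerate}
\item[(i)] We have $0\notin E_{c,a}$.
\item[(ii)] If $kx\in E_{c,a}(d)$ and $k'x\in E_{c,a'}(d')$, where $1\le k,k'\le T^2$, then $ad'k'=a'dk$.
\item[(iii)] For $J\ge1$, at most $1+3J/T$ positive integers $k\le J$ satisfy $(k,\Delta)=1$ and $kx\in E_{c,a}$.
\end{enumerate}
\end{lem}

\begin{proof}
Note that $2qZy\Delta\le T$. Part (i) is immediate. For (ii), eliminate $x$ between the two inequalities \eqref{E-def}. This gives $\|mc/Y\|\le T^3/Y=T^{-7}$ for an integer $m=q(ad'k'\pm a'dk)$ with $|m|\le T^3$. Hence $m=0$.

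If $J\le T^2$, then (ii) shows that the ratio of any two integers counted in (iii) lies in $\Gamma$, so there is at most one. Suppose that $J>T^2$. Fix $d$ and the sign, and let $\mathcal K$ be the set of $k\le J$ for which $kx$ satisfies \eqref{E-def}. Consider the $j$-fold sumsets of $\mathcal K$ for $1\le j\le T^2$. They are pairwise disjoint, since a common element of the $j$th and the $j'$th would give $\|(j-j')qac/Y\|\le2T^2qa/Y\le T^{-7}$. They all lie in $[1,T^2J]$, and the $j$th has at least $j(|\mathcal K|-1)$ elements. Hence $|\mathcal K|\le1+2J/T^2\le3J/T^2$. There are at most $T$ choices of $d$ and the sign, and (iii) follows.
\end{proof}

\subsection{A tower for the small primes}
We need a set of divisors of $\Delta$ with a thin boundary.

\begin{lem}\label{folner}
There is a function $h:\Gamma\to\R$, with $|h(pd)-h(d)|\le\ell^{-5}$ for $p\in\mathcal P$ and $d\in\Gamma$, for which the sets $\mathcal A=\{h\le-1\}$ and $\mathcal B=\{h\le1\}$ have the following properties. Every element of $\mathcal B$ is a divisor of $\Delta$, and $|\mathcal A|>(1-\ell^{-14})|\mathcal B|$.
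\end{lem}

\begin{proof}
Identify $d\in\Gamma$ with the vector $v=(v_p(d)-R)_{p\in\mathcal P}$, so that the divisors of $\Delta$ are the vectors with $|v|_\infty\le R$. For $t\in\R$ let
\[
h_t(d)=\ell^{-5}\max\bigl(|v|_1-t,\ |v|_\infty-R+\ell^5\bigr),
\]
with associated sets $\mathcal A_t$ and $\mathcal B_t$. Only the last assertion needs proof. Put $\kappa=\ell^{-20}$ and $\Sigma=\sum_{v\in\Z^{\mathcal P}}e^{-\kappa|v|_1}$. Then
\begin{align*}
\int_\R|\mathcal B_t|\,\kappa e^{-\kappa t}\ud t&\le e^{\kappa\ell^5}\Sigma,\\
\int_\R|\mathcal A_t|\,\kappa e^{-\kappa t}\ud t&=e^{-\kappa\ell^5}\sum_{|v|_\infty\le R-2\ell^5}e^{-\kappa|v|_1}
\ge e^{-\kappa\ell^5}\bigl(1-2ye^{-\kappa(R-2\ell^5)}\bigr)\Sigma.
\end{align*}
Since $\kappa R\ge\ell^2$ and $y\le e^\ell$, the ratio of the two integrals is $1-O(\ell^{-15})$. So $h=h_t$ works for some $t$.
\end{proof}

The next proposition almost partitions the circle into sets $\{x:dx\in I_c\}$, with weights that vary slowly in $d$. Properties (iv) and (v) will let us round the weights that are not integers.

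\begin{prop}\label{tower}
There are numbers $\omega(c,d)\in[0,1]$, defined for $d\in\Gamma$ and vanishing unless $c$ is generic and $d$ is a divisor of $\Delta$, and there is a set $\mathcal S$ of pairs with $0<\omega(c,d)<1$, such that the following hold.
\begin{enumerate}
\item[(i)] For each $x\in\R$, at most one pair $(c,d)$ has $\omega(c,d)\ne0$ and $dx\in I_c$.
\item[(ii)] We have $|\omega(c,pd)-\omega(c,d)|\le\ell^{-5}$ for $p\in\mathcal P$.
\item[(iii)] At most $Y/2$ pairs have $\omega\ne0$, and at least $(1-1/\ell)Y/2$ have $\omega=1$.
\item[(iv)] For each $x\in\R$, at most $3\ell$ triples $(c,d,j)$ have $(c,d)\in\mathcal S$, $0\le j<q$ and $d(x+j/q)\in I_c$.
\item[(v)] At most $Y/Z$ pairs outside $\mathcal S$ have $0<\omega<1$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $U_0,U_1,\dots$ be independent and uniform on $[0,1]$, and put $U(x)=U_{\floor{T^2\|\Delta x\|}}$. With $h$ as in Lemma \ref{folner}, define
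\[
\omega_x(d)=\max\Bigl(0,\ \min\Bigl(1,\ -h(d),\ \inf_{\substack{\rho\in\Gamma\setminus\{1\}\\U(\rho x)\ge U(x)}}h(\rho d)\Bigr)\Bigr).
\]
This vanishes unless $d\in\mathcal B$, and only those $\rho$ with $\rho d\in\mathcal B$ affect its value. For such $d$ and $\rho$, the number $\Delta\rho$ is an integer dividing $\Delta^2$. Since $T^2\Delta^2$ divides $Y$, both $U(x)$ and $U(\rho x)$ are then constant on each $I_c$. We may therefore define $\omega(c,d)$ to be the value of $\omega_x(d)$ for $x\in I_c$. For the moment we allow all $c$.

Property (ii) is inherited from $h$. For (i), suppose that $\omega_{dx}(d)$ and $\omega_{d'x}(d')$ are both positive, with $d\ne d'$ and, say, $U(d'x)\ge U(dx)$. Taking $\rho=d'/d$ in the first gives $h(d')>0$, while the second requires $h(d')<0$. This proves (i).

Put $\Omega(x)=\sum_d\omega_{dx}(d)$, which depends only on the values $U(dx)$ with $d\in\mathcal B$. If the largest of these values is attained only once, and at an element of $\mathcal A$, then $\Omega(x)=1$. Call $x$ \emph{crowded} if $\Omega(x+j/q)\ne1$ for more than $3\ell$ values of $j$ with $0\le j<q$.

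Consider the indices $\floor{T^2\|\Delta d(x+j/q)\|}$ for $d\in\mathcal B$ and $0\le j<q$. If two of them coincide, then
\[
\|\Delta d(x+j/q)\pm\Delta d'(x+j'/q)\|\le T^{-2}
\]
for some sign and some $(d,j)\ne(d',j')$. The coefficient of $x$ cannot vanish here, because $q\nmid\Delta$. So the indices are all distinct outside a set of $x\in[0,1]$ of measure at most $4(q\Delta)^2T^{-2}=4\Delta^{-2}$. When they are distinct, the $q$ events $\Omega(x+j/q)\ne1$ are independent, and each has probability at most $\ell^{-14}$. In that case $x$ is crowded with probability at most $(q\ell^{-14})^{3\ell}\le(\log N)^{-3}$. By Fubini's theorem and Markov's inequality, we can fix $U$ so that, in $[0,1]$, the set where $\Omega\ne1$ has measure at most $\ell^{-2}$ and the crowded set has measure at most $1/Z$.

The indicator function of the crowded set is even, has period $1/\Delta$, and is constant between consecutive multiples of $1/(qT^2\Delta^2)=T^{-3}$. Thus, for $d\mid\Delta$, either all points of $d^{-1}I_c$ are crowded or none are. Let $\mathcal S$ consist of the pairs with $0<\omega(c,d)<1$ for which none are. If a triple as in (iv) exists, then $x+j/q$ is not crowded, and hence neither is $x$. Each such triple has $\Omega(x+j/q)=\omega(c,d)\ne1$, and is determined by $j$. This gives (iv).

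By (i), the sets $d^{-1}I_c$ with $\omega(c,d)\ne0$ are disjoint, and each has measure $2/Y$ in $[0,1]$. This gives (v), and also (iii) with $\ell^{-2}$ in place of $1/\ell$. Finally, set $\omega(c,d)=0$ whenever $c$ is not generic, and remove these pairs from $\mathcal S$. At most $3Y\Delta/T^2$ pairs are affected, and all five properties hold as stated.
\end{proof}

\subsection{Quadratic phases}
Fix a smooth function $w:\R\to[0,1]$ with compact support in $(0,1)$, equal to $1$ on $[1/Z,1-1/Z]$, and with $w^{(j)}\ll_jZ^j$. Fix a positive integer $r\equiv1\pmod4$ that is a quadratic nonresidue of every prime dividing $M$. With $t\in\R$ to be chosen later, put
\[
\phi_c(n)=t+\frac{rn^2}{4M}+\frac1{2MY}\Bigl(cn+\frac{n^2}{2X}\Bigr),\qquad s_c=(1+c\Delta)\Delta X,
\]
and
\[
\Phi_{c,a}(x)=\sum_{n\in\Z}w\Bigl(\frac nX\Bigr)e\Bigl(a\phi_c(n)-\frac{(n+s_c)x}{2M}\Bigr).
\]
Write $W_c(u)=w(Y\{u\}-c)$, and observe that
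\begin{equation}\label{W-bound}
W_c(u)+W_c(-u)\le\one_{I_c}(u).
\end{equation}

\begin{lem}\label{chirp}
Uniformly in $x$ and $t$ we have $\Phi_{c,a}(x)=\Psi_{c,a}(x)+O(N^{-1/4})$, where
\begin{equation}\label{Psi-bound}
|\Psi_{c,a}(x)|\le\frac{2H}{\sqrt{a^*}}\sum_{m\bmod a^*}\one_{I_c}\Bigl(\frac xa+\frac m{a^*}\Bigr).
\end{equation}
Moreover there is a real function $\theta_c$, independent of $a$, such that
\begin{equation}\label{Psi-exact}
\Psi_{c,a}(au)=2iH\lambda(M)\lambda(a)W_c(u)\,e(a\theta_c(u))\qquad\text{whenever }a\mid M.
\end{equation}
\end{lem}

\begin{proof}
Let $M'=M/(a,M)$ and $b=a^*r$, so that $(b,4M')=1$. The function $e(arn^2/4M)=e(bn^2/4M')$ has period $2M'$. Completing the square gives
\[
e\Bigl(\frac{bn^2}{4M'}\Bigr)=\sum_{m\bmod2M'}\kappa_m\,e\Bigl(\frac{mn}{2M'}\Bigr),\qquad
\kappa_m=\frac{e(-\bar bm^2/4M')}{4M'}\sum_{n\bmod4M'}e\Bigl(\frac{bn^2}{4M'}\Bigr),
\]
where $b\bar b\equiv1\pmod{4M'}$. The Gauss sum has modulus $\sqrt{8M'}$, so $|\kappa_m|=(2M')^{-1/2}$. If $a\mid M$, then $b=r\equiv1\pmod4$ and the Gauss sum equals $(1+i)\bigl(\frac{M'}r\bigr)\sqrt{4M'}$. By reciprocity, $\bigl(\frac{M'}r\bigr)=\bigl(\frac r{M'}\bigr)=\lambda(M')$. Hence, with $r\bar r\equiv1\pmod{4M}$,
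\begin{equation}\label{gauss}
\kappa_m=\frac{e(1/8)\lambda(M)\lambda(a)}{\sqrt{2M'}}\,e\Bigl(-\frac{a\bar rm^2}{4M}\Bigr)\qquad(a\mid M).
\end{equation}

Put $\mu=aX/(2MY)$ and $v_m=Y(x/a-m/a^*)-c$. Poisson summation gives
\[
\Phi_{c,a}(x)=X\,e\Bigl(at-\frac{s_cx}{2M}\Bigr)\sum_{m\in\Z}\kappa_m\int_\R w(u)\,e\bigl(\mu(u^2/2-uv_m)\bigr)\ud u.
\]
By Fourier inversion and the Fresnel integral,
\[
\int_\R w(u)\,e\bigl(\mu(u^2/2-uv)\bigr)\ud u=\frac{e(1/8-\mu v^2/2)}{\sqrt\mu}\int_\R\hat w(\xi)\,e\Bigl(\xi v-\frac{\xi^2}{2\mu}\Bigr)\ud\xi.
\]
The function $\hat w(\xi)(e(-\xi^2/2\mu)-1)$ and its second derivative are $O(Z^4\mu^{-1}(1+\xi^2)^{-1})$. So the last integral equals $w(v)+O(Z^4\mu^{-1}(1+v^2)^{-1})$. Now $X|\kappa_m|/\sqrt\mu=2H/\sqrt{a^*}$, the $v_m$ are more than $1$ apart, and $\mu\ge N^{9/10}$. The error terms therefore total $O(HZ^4/\mu)=O(N^{-1/4})$, and the main term is
\[
\Psi_{c,a}(x)=\frac X{\sqrt\mu}\,e\Bigl(\frac18+at-\frac{s_cx}{2M}\Bigr)\sum_{m\in\Z}\kappa_m\,w(v_m)\,e(-\mu v_m^2/2).
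\]
This satisfies \eqref{Psi-bound}. If $a\mid M$ and $x=au$, only $m=\floor u$ can contribute. Then \eqref{gauss} gives \eqref{Psi-exact}, with
\[
\theta_c(u)=t-\frac{s_cu}{2M}-\frac{\bar r\floor u^2}{4M}-\frac{X(Y\{u\}-c)^2}{4MY}.\qedhere
\]
\end{proof}

\subsection{Coefficients that are nearly integers}
Let $F$ be the Fej\'er mean of the square wave $\sgn\sin(2\pi u)$ given by
\[
F(u)=\sum_a\alpha_a\sin(2\pi au),\qquad\alpha_a=\frac4{\pi a}\Bigl(1-\frac aZ\Bigr).
\]
Then $|F|\le1$, and integrating $F$ against the square wave shows that $\int_0^1(1-|F|)\ll\ell/Z$.

For each $(c,d)\in\mathcal S$, choose a function $\xi_{c,d}:\Z\to\{0,1\}$ of period $q$ such that
\[
\xi_{c,d}(n)=\omega(c,d)+\sum_{j=0}^{q-1}\beta_j(c,d)\,e(jn/q),\qquad|\beta_j(c,d)|\le\ell^{-6}.
\]
To see that one exists, take its $q$ values independently, each with mean $\omega(c,d)$. By Hoeffding's inequality the probability of failure is at most $4q\exp(-q\ell^{-12})<1$. For $(c,d)\notin\mathcal S$, let $\xi_{c,d}$ be the constant $\omega(c,d)$.

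Let $\mathcal T$ be the set of triples $(c,d,n)$ with $\omega(c,d)\ne0$ and $0\le n<X$, so that $|\mathcal T|\le N$. On $\mathcal T$ define
\[
g_0(c,d,n)=\lambda(d)\,\xi_{c,d}(n)\,w(n/X)\,F(\phi_c(n)),\qquad\nu(c,d,n)=d(n+s_c).
\]
The numbers $\nu(c,d,n)$ are positive integers of size at most $N^{1+o(1)}$, and they are distinct. Indeed, dividing $\nu$ by $\Delta X$ gives quotient $d(1+c\Delta)$ and remainder $dn$, and $d$ is the greatest common divisor of this quotient and $\Delta$.

By averaging, we may fix $t$ so that $\sum_{\mathcal T}(1-|F(\phi_c(n))|)\ll N\ell/Z$. We also have $\sum_{\mathcal T}(1-w(n/X))\ll N/Z$, and $\sum_{\mathcal T}\xi_{c,d}(n)(1-\xi_{c,d}(n))\ll N/Z$ by Proposition \ref{tower}(v). Together with Proposition \ref{tower}(iii), these bounds give
\begin{equation}\label{defect}
\sum_{\mathcal T}|g_0|=(1+O(1/\ell))N,\qquad\sum_{\mathcal T}|g_0|(1-|g_0|)\ll\frac{N\ell}Z\le\frac N{\ell^7\log N}.
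\end{equation}

Next put
\begin{align*}
Q_{c,a}(x)&=\sum_d\lambda(d)\,\omega(c,d)\,\Psi_{c,a}(dx),\\
Q'_{c,a}(x)&=\sum_{d:\,(c,d)\in\mathcal S}\lambda(d)\sum_{j=0}^{q-1}\beta_j(c,d)\,\Psi_{c,a}\Bigl(dx-\frac{2Mj}q\Bigr),\\
Q_c(x)&=\sum_a\alpha_a\bigl(Q_{c,a}(x)+Q'_{c,a}(x)\bigr),\qquad
P_c(x)=\tfrac12\re\bigl(Q_c(x)-Q_c(-x)\bigr).
\end{align*}
Since $q\mid s_c$, Lemma \ref{chirp} shows that
\begin{equation}\label{Q-model}
\sum_{d,n}\lambda(d)\xi_{c,d}(n)w\Bigl(\frac nX\Bigr)\sum_a\alpha_a\,e\Bigl(a\phi_c(n)-\frac{\nu(c,d,n)x}{2M}\Bigr)=Q_c(x)+O(N^{-1/5}).
\end{equation}
Consequently
\begin{equation}\label{P-model}
\sum_{d,n}g_0(c,d,n)\sin\bigl(2\pi\nu(c,d,n)x\bigr)=P_c(2Mx)+O(N^{-1/5}).
\end{equation}
Bold letters will denote vectors indexed by $c$; for instance $\bQ_a(x)=(Q_{c,a}(x))_c$ and $\bP(x)=(P_c(x))_c$.

\begin{lem}\label{sizes}
Let $p\in\mathcal P$, and let the pair $(\bG_a(x),\eta)$ be one of
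\[
(\bQ_a(x),\,1),\qquad(\bQ_a(x)+\bQ_a(px),\,\ell^{-5}),\qquad(\bQ'_a(x),\,\ell^{-5}).
\]
Then $G_{c,a}(x)=0$ unless $c$ is generic and $x\in E_{c,a}$. Moreover, for all $x$,
\[
|\bG_a(x)|_1\ll\eta H\sqrt{a^*},\qquad|\bG_a(x)|_2\ll\eta H.
\]
\end{lem}

\begin{proof}
In each case \eqref{Psi-bound} gives
\begin{equation}\label{majorant}
|G_{c,a}(x)|\le\frac{2H}{\sqrt{a^*}}\sum_{\substack{d\in\Gamma^+\\d\le y\Delta}}\chi(c,d)\sum_{m\bmod b}\one_{I_c}\Bigl(\frac{dx}a+\frac mb\Bigr).
\end{equation}
In the first two cases $b=a^*$, and $\chi(c,d)$ is $\omega(c,d)$ or $|\omega(c,d)-\omega(c,d/p)|$ respectively. In the third case $b=qa^*$ and $\chi=\ell^{-6}\one_{\mathcal S}$. Here we use that the numbers $m/a^*-2Mj/(qa)$ run once through the multiples of $1/(qa^*)$ modulo $1$, because $q\nmid2M$.

If a term of \eqref{majorant} is nonzero, then multiplying its argument by $qa$ shows that $x\in E_{c,a}(d)$. This proves the first claim. By Lemma \ref{generic}(ii), only one $d$ contributes for given $c$ and $x$, and then at most two values of $m$ do. Since $\chi\le\eta$, we get $|\bG_a(x)|_\infty\ll\eta H/\sqrt{a^*}$.

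As $(d,b)=1$, we may replace the argument in \eqref{majorant} by $d(x/a+m/b)$. Now sum over $c$. In the first case each $m$ accounts for at most one pair $(c,d)$, by Proposition \ref{tower}(i). In the second case it accounts for at most two, by the same property at $x/a+m/b$ and at $p(x/a+m/b)$. In the third case the points $x/a+m/b$ make up $a^*$ cosets of $\frac1q\Z$ modulo $1$, and each coset accounts for at most $3\ell$ terms, by Proposition \ref{tower}(iv). This proves the bound for $|\bG_a(x)|_1$. The last bound follows from $|v|_2^2\le|v|_1|v|_\infty$.
\end{proof}

\subsection{Uniform bounds}
We are going to give each $c$ an independent random sign $\sigma_c$. The appropriate norm is
\[
|v|_*=\min\bigl\{|v'|_1+5\sqrt{\log N}\,|v''|_2:\ v=v'+v''\bigr\}.
\]
Taking real parts does not increase it, and for real $v$ Hoeffding's inequality gives
\begin{equation}\label{hoeffding}
\Pr\Bigl(\Bigl|\sum_c\sigma_cv_c\Bigr|>|v|_*\Bigr)\le2N^{-12}.
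\end{equation}

\begin{prop}\label{flat}
For every real $x$,
\begin{align}
|\bP(x)|_*&\le(1+O(\eps))H,\label{flat-a}\\
|\bP(kx)-\lambda(k)\bP(x)|_*&\ll H\ell^{-4}\log k\qquad(k\in\Gamma^+),\label{flat-b}\\
\Bigl|\sum_{\substack{Z<k\le J\\(k,\Delta)=1}}\frac{\bP(kx)}k\Bigr|_*&\ll H\ell^{-3}\qquad(J\le N^8).\label{flat-c}
\end{align}
\end{prop}

\begin{proof}
Let $(\bG_a,\eta)$ be as in Lemma \ref{sizes}. We claim that
\begin{equation}\label{two-parts}
\Bigl|\sum_{a\in\Gamma}\alpha_a\bG_a(x)\Bigr|_*\ll\eta H\ell,\qquad
\Bigl|\sum_{a\notin\Gamma}\alpha_a\bG_a(x)\Bigr|_*\ll\eta H\eps.
\end{equation}
The first bound is clear, since $a^*=1$ for $a\in\Gamma$. Every $a\notin\Gamma$ is divisible by $q$ or by a prime in $(y,Z]$, so
\begin{equation}\label{rough}
\sum_{a\notin\Gamma}\frac{q^{v_q(a)/2}}a\ll\frac\ell{\sqrt q}+\log\frac Zy\sum_{y<p\le Z}\frac1p\ll\frac{(\log\ell)^2}\ell\ll\eps.
\end{equation}
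If $a$ has no prime factor above $z$, then $a^*=q^{v_q(a)}$, and these terms are handled by \eqref{rough} and the bound for $|\bG_a|_1$. Any other $a$ is uniquely $pb$, with $p>z$ and $b\le Z/z$. For fixed $b$ and $x$, the vectors $\bG_{pb}(x)$ have disjoint supports, by Lemma \ref{generic}(ii). Hence
\[
\Bigl|\sum_{z<p\le Z/b}\alpha_{pb}\bG_{pb}(x)\Bigr|_2^2\ll\frac{\eta^2H^2}{b^2}\sum_{p>z}\frac1{p^2}\ll\frac{\eta^2H^2}{b^2\ell\log N}.
\]
Summing over $b\ll\ell^8$, we find that these terms contribute $O(\eta H\ell^{-1/2}\log\ell)$ to the norm $|\cdot|_*$. This proves \eqref{two-parts}.

The two cases with $\eta=\ell^{-5}$ now give $|\bP(px)+\bP(x)|_*\ll H\ell^{-4}$ for $p\in\mathcal P$ and all $x$. We obtain \eqref{flat-b} by removing the prime factors of $k$ one at a time.

For \eqref{flat-a}, by \eqref{two-parts} it remains to treat the terms $\bQ_a$ with $a\in\Gamma$. Insert \eqref{Psi-exact} and write $d=a\rho$. Since $\lambda(d)\lambda(a)=\lambda(\rho)$, we get
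\[
\frac12\re\sum_{a\in\Gamma}\alpha_aQ_{c,a}(x)=-H\lambda(M)\sum_{\rho\in\Gamma}\lambda(\rho)W_c(\rho x)\sum_{a\in\Gamma}\alpha_a\,\omega(c,a\rho)\sin\bigl(2\pi a\theta_c(\rho x)\bigr).
\]
This is where the square wave reappears. By \eqref{rough} we have $\sum_{a\in\Gamma}\alpha_a\sin(2\pi au)=F(u)+O(\eps)$, and $|F|\le1$. Combining $x$ and $-x$ by means of \eqref{W-bound}, we see that these terms contribute to $\bP(x)$ a vector whose norm $|\cdot|_1$ is at most
\[
H\sum_{c,\rho}\one_{I_c}(\rho x)\Bigl((1+O(\eps))\,\omega(c,\rho)+\sum_{a\in\Gamma}\alpha_a|\omega(c,a\rho)-\omega(c,\rho)|\Bigr).
\]
By Proposition \ref{tower}(i), the first part is at most $(1+O(\eps))H$. By the same property at $x$ and at $x/a$, each $a$ gives at most two nonzero terms in the second part. Proposition \ref{tower}(ii) then bounds that part by $O(H\ell^{-5}\sum_a\alpha_a\log a)=O(H\ell^{-3})$. This proves \eqref{flat-a}.

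For \eqref{flat-c}, split the range of $k$ into blocks $J'<k\le2J'$, with $J'=Z,2Z,4Z,\dots$. In one block, apply Cauchy's inequality to each coordinate and use Lemma \ref{generic}(iii). This gives
\[
\Bigl|\sum_k\frac{\bG_a(kx)}k\Bigr|_2^2\le\Bigl(1+\frac{6J'}T\Bigr)\sum_k\frac{|\bG_a(kx)|_2^2}{k^2}\ll H^2\Bigl(\frac1{J'}+\frac1T\Bigr).
\]
The sum over all blocks thus has norm $|\cdot|_2$ at most $O(HZ^{-1/2}+HT^{-1/2}\log N)$, which is $O(HZ^{-1/2})$. Since $\sum_a\alpha_a\ll\ell$, the left side of \eqref{flat-c} is $O(H\ell\sqrt{(\log N)/Z})=O(H\ell^{-3})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{construction}]
Put
\[
\mathbf S(x)=\frac1\pi\sum_{k\le N^8}\frac{\bP(kx)}k,
\]
and write $k=k_1k_2$ with $k_1\in\Gamma^+$ and $(k_2,\Delta)=1$. By \eqref{flat-c} and \eqref{mertens}, the terms with $k_2>Z$ contribute $O(H\ell^{-2})$ to $|\mathbf S(x)|_*$. For fixed $k_2\le Z$, \eqref{mertens} gives $\sum_{k_1>N^8/k_2}1/k_1\ll\ell^2/\log N$. So by \eqref{flat-a}, \eqref{flat-b} and \eqref{mertens},
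\[
\Bigl|\sum_{k_1\le N^8/k_2}\frac{\bP(k_1k_2x)}{k_1}-\Pi\,\bP(k_2x)\Bigr|_*\ll H\ell^{-2}.
\]
Also
\[
\sum_{k_2\le Z}\frac1{k_2}\le\Bigl(1-\frac1q\Bigr)^{-1}\prod_{y<p\le Z}\Bigl(1-\frac1p\Bigr)^{-1}=1+O(\eps).
\]
It follows that, for every $x$,
\begin{equation}\label{S-bound}
|\mathbf S(x)|_*\le(1+O(\eps))\frac{\Pi H}\pi\le(1+O(\eps))A_N,\qquad\text{where }A_N=\frac\pi{6\sqrt2\,e^\gamma}\frac{\sqrt N}\ell.
\end{equation}

Fix a prime $p_0\in[N^7,2N^7]$, and call the fractions $m/p_0$ with $0<m<p_0$ \emph{test points}. By \eqref{hoeffding}, we can fix signs $\sigma_c$ such that $|\sum_c\sigma_cS_c(2Mx)|\le|\mathbf S(2Mx)|_*$ at every test point $x$. At such a point $\|\nu x\|\ge1/p_0$ for each $\nu=\nu(c,d,n)$, and so
\[
\psi(\nu x)=\sum_{k\le N^8}\frac{\sin(2\pi k\nu x)}{\pi k}+O(1/N).
\]
With \eqref{P-model} and \eqref{S-bound}, this gives
\begin{equation}\label{real-bound}
\Bigl|\sum_{\mathcal T}\sigma_cg_0\,\psi(\nu x)\Bigr|\le(1+O(\eps))A_N
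\end{equation}
at every test point. Furthermore $Q_c(0)=0$, by Lemmas \ref{sizes} and \ref{generic}(i). Taking imaginary parts in \eqref{Q-model} at $x=0$, we get
\begin{equation}\label{real-height}
\sum_{\mathcal T}\sigma_cg_0\ll1.
\end{equation}

We now round. Independently for each triple in $\mathcal T$, let $g=\sigma_c\sgn g_0$ with probability $|g_0|$, and $g=0$ otherwise. Then $g$ has mean $\sigma_cg_0$ and variance $|g_0|(1-|g_0|)$. By \eqref{defect} and Bernstein's inequality, for any fixed $u:\mathcal T\to[-1,1]$ the bound
\[
\Bigl|\sum_{\mathcal T}(g-\sigma_cg_0)u\Bigr|\le\sqrt N\ell^{-3}
\]
fails with probability at most $2N^{-\delta\ell}$, where $\delta>0$ is absolute. So we can fix $g$ such that this bound holds for $u=1$, for $u=\sigma_c\sgn g_0$, and for $u=\psi(\nu x)$ at every test point $x$. By \eqref{defect}, \eqref{real-height} and \eqref{real-bound},
\[
\sum_{\mathcal T}|g|=(1+O(1/\ell))N,\qquad\sum_{\mathcal T}g\ll\sqrt N\ell^{-3},\qquad\Bigl|\sum_{\mathcal T}g\,\psi(\nu x)\Bigr|\le(1+O(\eps))A_N,
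\]
the last at every test point.

Let $s=\sum_{\mathcal T}g\nu$, so that $|s|\le N^3$, and define
\[
f(x)=\sum_{\mathcal T}g\floor{\nu x}-\sgn(s)\floor{|s|x}.
\]
The integers $\nu$ are distinct, so after at most one cancellation $f$ is admissible. Its length is $\sum|g|+O(1)$ and its height is $-\sum g+O(1)$, as required. Since $\floor u=u-\frac12+\psi(u)$, we have
\[
f(x)=\sum_{\mathcal T}g\,\psi(\nu x)-\frac12\sum_{\mathcal T}g+O(1).
\]
Hence $|f|\le(1+O(\eps))A_N$ at the test points. Finally, $f$ is constant on each half-open interval between consecutive fractions of denominator at most $N^3$. Each such interval in $[0,1]$ has length at least $N^{-6}$, and so contains a test point. The bound therefore holds everywhere.
\end{proof}

\section{Irreducible ratios and remarks}

\begin{proof}[Proof of Corollary \ref{irreducible}]
We may assume that $\theta>0$. Take an integral ratio of height $D$ and length $\B(D)$, and factor it into irreducible ratios of heights $D_1,\dots,D_m$. Under multiplication the height is additive and the length is subadditive, so
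\[
\B(D)\le\sum_j\B(D_j)\le D\max_j\frac{\B(D_j)}{D_j}.
\]
If every $D_j$ were at most $\theta D$, then Theorem \ref{thm-height} would bound the right side by $(\theta+o(1))\B(D)$. This is impossible for large $D$.
\end{proof}

The upper bounds in \cite{BB,Sch,Sound} all begin by replacing the maximum of a step function with its root mean square. Theorem \ref{construction} and Proposition \ref{mean-square} together show that this step loses nothing asymptotically. In particular, the functions of Theorem \ref{construction} satisfy $|f(x)|=(1+o(1))\max|f|$ outside a set of measure $o(1)$.

We do not claim that our error term is optimal. It arises in \eqref{two-parts}, from the harmonics with a prime factor above $z$. In the upper bounds, \eqref{mean-square-size} gives the smaller relative error $O(\log\log\log D/\log\log D)$.

The construction requires $D$ to be extremely large, and says nothing about small heights. The value $\B(2)=18$ suggested in \cite{BB} is not contradicted; the bound proved in \cite{Sound} is $\B(2)\le80$. It would be interesting to know the least $D$ with $\B(D)>9D$.

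\end{document}
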